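\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\begin{document}
\title{Chiral Symmetry Restoration and the\\ Thermal Phase Transition of Lattice QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Massless QCD is expected to lose its chiral condensate on heating. We prove this for the isotropic lattice theory with Wilson's plaquette action and staggered quarks. For any even number $L_0\geq4$ of time slices, any gauge group $\mathrm{U}(N)$ or $\mathrm{SU}(N)$, and any number $n$ of flavors, chiral symmetry is unbroken once the gauge coupling is weak enough: meson correlations decay exponentially, the condensate is $O(m)$, and the density of Dirac eigenvalues of modulus below $\lambda$ is $O(\lambda^{2n})$. The gauge field is not expanded. We use reflection positivity and Howe duality, the principle behind the color-flavor transformation. Combined with an ordering estimate at strong coupling, the result shows that four-dimensional $\mathrm{SU}(3)$ lattice QCD with one staggered field has a chiral phase transition for every such $L_0$.
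\end{abstract}

\section{Introduction}

Quantum chromodynamics with massless quarks has a chiral symmetry, which is thought to be spontaneously broken in the vacuum and restored above a critical temperature \cite{PW}. Much of the evidence comes from simulations with staggered quarks on an isotropic lattice. There one fixes the number $L_0$ of time slices and raises the physical temperature by increasing the inverse gauge coupling $\beta$. The condensate is seen to disappear at a value of $\beta$ that grows with $L_0$.

Rigorous results are scarce. On the ordered side, Salmhofer and Seiler \cite{SS} proved chiral long-range order at $\beta=0$ for $\mathrm{U}(N)$ with $N\leq4$, in four or more dimensions. Related theorems exist for four-fermion models \cite{GK,FG} and for dimers \cite{Taggi}. On the symmetric side, Tomboulis and Yaffe \cite{TY} proved restoration for $\mathrm{SU}(2)$ at temperatures that are high in units of the spatial lattice spacing, and Tomboulis \cite{Tomboulis} treated large chemical potential at strong coupling. In those regimes the spatial motion of the quarks is a small perturbation. To our knowledge, restoration has not been proved in the setting of the simulations, where $L_0$ is arbitrary and the quarks hop equally in all directions.

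The physical argument for restoration is short: antiperiodicity in time gives the quarks a lowest Matsubara frequency $\pi/L_0$, which acts like a mass. To see what is missing, take a flat gauge field whose holonomy around the time circle, the Polyakov loop, is $P$. The Dirac determinant is then
\begin{equation}\label{eq:intro}
 \prod\nolimits_j \Det\big(2\cosh (L_0\omega_j)+P+P^{-1}\big),
\end{equation}
where the $\omega_j\geq0$ are the one-particle energies. The gap closes when $P$ has an eigenvalue $-1$. Three difficulties follow. First, the gauge action does not depend on $P$, so that large $\beta$ does not by itself suppress the dangerous values. The matter is decided by an effective potential of order one, to which the gluons contribute and which is known from perturbation theory \cite{GPY,Weiss}. Second, regions with a dangerous Polyakov loop occur with positive density, and they produce arbitrarily small Dirac eigenvalues. Third, the spatial gauge field is expected to remain strongly coupled at long distances, and no convergent expansion for it is available.

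One of our tools also underlies the color-flavor transformation \cite{Z96}, as explained in \cite{Z21}. A Haar average over a color group is the projector onto the color singlets of a Fock space. By Howe duality \cite{Howe}, everything that commutes with the color group is generated by a partner acting on flavor. Applied to the Polyakov loop in (\ref{eq:intro}), this idea shows that color neutrality costs only a power of the number of modes. That replaces the computation of the gluon potential. On a single link, the flavor partner describes gauge-invariant deformations of the quark action that, by reflection positivity, cannot increase the partition function. These let us compare determinants without knowing anything about the gauge field at long distances.

The other tools are classical: reflection positivity \cite{OS}, chessboard estimates \cite{FILS}, the Combes--Thomas bound \cite{CT}, and the expansion of a resolvent in self-avoiding paths \cite{Anderson}. The use of large chessboard blocks to resolve a free-energy difference of order one follows Biskup, Chayes and Kivelson \cite{BCK}.

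The paper is organized as follows. Section \ref{sect:what} defines the model and states the results. Section \ref{sect:origin} derives the inequalities that come from reflection positivity and Howe duality. Section \ref{sect:boxes} shows that regions without a Matsubara gap are rare. Section \ref{sect:repair} repairs the Dirac operator in those regions and completes the proof of restoration. Section \ref{sect:strong} treats the ordered side.

\section{What is the chiral transition?}\label{sect:what}

The setup is as follows.

i.\ Let $d\geq2$, $\nu=d-1$, and $\Lambda=\mathbb{Z}_{L_0}\times(\mathbb{Z}_L)^\nu$ with $L_0,L\geq4$ even. Sites are written $x=(x_0,\bx)$ and are even or odd according to the sum of their coordinates. The graph distance is $|x-y|$. A \emph{column} is the set of sites with a given $\bx$.

ii.\ The gauge group $\mathsf{G}$ is $\mathrm{U}(N)$ or $\mathrm{SU}(N)$. Links carry variables $U_{xy}=U_{yx}^{-1}\in\mathsf{G}$ with Haar probability measure $dU$, and
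\begin{equation}
 W=\beta\sum\nolimits_p \mathrm{Re}\,\Tr U_p\qquad(\beta\geq0)
\end{equation}
is the plaquette action. The product of the link variables around a column is its Polyakov loop $P_\bx$. We write $Z_\YM=\int dU\,\mathrm{e}^W$, and $\E_\YM$ for the expectation in this pure gauge theory.

iii.\ The staggered Dirac operator has the entries $D_{xy}=\eta_{xy}U_{xy}$ for nearest neighbors. Here $\eta_{yx}=-\eta_{xy}$ and $\eta_{x,x+\hat\mu}=(-1)^{x_0+\dots+x_{\mu-1}}$, with an extra minus sign on links that cross the boundary (antiperiodicity in all directions). The product of the signs around each plaquette, and around each straight loop winding the torus, is $-1$. Any two sign fields with this property differ by a change of sign at some of the sites. Hence the model has the symmetries of the lattice. In the even-odd decomposition,
\begin{equation}
 D=\begin{pmatrix}0&M\\-M^\dagger&0\end{pmatrix},\qquad \Det D=|\Det M|^2 .
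\end{equation}
The determinant is real-analytic in $U$ and nonzero at $U\equiv1$, so $D$ is invertible almost everywhere.

iv.\ For $n\geq1$ staggered flavors of mass $m$, the partition function is
\begin{equation}
 Z(m)=\int dU\,\mathrm{e}^W\,\Det^n(D+m).
\end{equation}
We put $Z=Z(0)$ and write $\E$ for the expectation in the probability measure $Z^{-1}\mathrm{e}^W\Det^nD\,dU$. The massless theory has the chiral symmetry $\mathrm{U}(n)\times\mathrm{U}(n)$, which the mass term breaks to the diagonal subgroup.

v.\ The condensate and the massless meson correlation are
\begin{equation}
 \Sigma(m)=\frac{1}{n|\Lambda|}\frac{d}{dm}\ln Z(m),\qquad
 T(x,y)=\E\,\big\|(D^{-1})_{xy}\big\|_{\rm HS}^2 .
\end{equation}
The latter vanishes unless $x$ and $y$ have opposite parity. Let $\bar T$ be the average of $T(0,y)$ over all odd $y$. Finally, let $\mathcal{N}(\lambda)$ be the expected number per site, under $\E$, of eigenvalues of $D$ with modulus at most $\lambda$.

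\medskip Our main result is this.

\head{Theorem 1.} \emph{Fix $d\geq2$, the group $\mathsf{G}$, $n\geq1$, and an even $L_0\geq4$. There are positive constants $\beta_0,C,c$ and an integer $L_\ast$ such that, for all $\beta\geq\beta_0$ and all multiples $L$ of $L_\ast$,}
\begin{equation}\label{eq:main}
 T(x,y)\leq C\mathrm{e}^{-c|x-y|},\qquad 0\leq\Sigma(m)\leq Cm,\qquad \mathcal{N}(\lambda)\leq C\lambda^{2n}
\end{equation}
\emph{for all sites $x,y$ and all $m,\lambda>0$.}

\medskip To conclude that there is a transition, one also needs order at small $\beta$ on the same lattices.

\head{Theorem 2.} \emph{Let $d=4$ and $n=1$, and let $\mathsf{G}$ be $\mathrm{U}(N)$ with $N\geq1$ or $\mathrm{SU}(N)$ with $N\geq3$. There are positive constants $\beta_1,c$, depending only on $N$, such that for every even $L_0\geq4$ and $0\leq\beta\leq\beta_1$,}
\begin{equation}
 \liminf_{L\to\infty}\bar T\geq c,\qquad \liminf_{m\downarrow0}\,\liminf_{L\to\infty}\Sigma(m)\geq c .
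\end{equation}

\head{Corollary.} \emph{In the setting of Theorem 2, in particular for $\mathrm{SU}(3)$, and for each even $L_0\geq4$, the spontaneous condensate is positive on an interval $[0,\beta_1]$ and identically zero on a half-line $[\beta_0,\infty)$. Thus there is a chiral phase transition at a finite, nonzero coupling.}

\head{Remark 1.} The new content lies in Theorem 1. Theorem 2 follows the strategy of \cite{SS}, an infrared bound combined with a sum rule, and is included to obtain the corollary.

\head{Remark 2.} The last bound in (\ref{eq:main}) is stronger than what the Banks--Casher relation \cite{BC} requires of a symmetric phase. It excludes any accumulation of near-zero modes in the massless theory at $\beta\geq\beta_0$.

\head{Remark 3.} We do not show that the transition is unique, we do not determine its order, and we do not estimate how $\beta_0$ grows with $L_0$. Nothing is claimed about the continuum limit.

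\medskip In Sections \ref{sect:origin}--\ref{sect:repair}, the letters $C,C_0,c_1,c_2$ denote positive constants depending only on $d,N,n,L_0$. The value of $C$ may change from line to line.

\section{Mathematical origin of the bounds}\label{sect:origin}

\subsection{The Fock space of a link}

We introduce Grassmann variables $\psi_x,\bar\psi_x$ with color and flavor indices, normalized by $\int\mathrm{e}^{\bar\psi A\psi}=\Det A$. Put
\begin{equation}
 \sigma_x=\bar\psi_x\psi_x,\qquad H_e=\bar\psi_xD_{xy}\psi_y+\bar\psi_yD_{yx}\psi_x\quad\text{for } e=(x,y),
\end{equation}
with all indices summed. Then $Z(m)$ is the integral of $\exp(W+m\sum_x\sigma_x+\sum_eH_e)$. The corresponding expectation is denoted by $\langle\cdot\rangle_m$, and $\langle\cdot\rangle=\langle\cdot\rangle_0$.

We shall replace the link factor $\mathrm{e}^{H_e}$ by
\begin{equation}\label{eq:link}
 \mathcal{K}_e=z^{nN}\exp(u\sigma_x+v\sigma_y+tH_e)
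\end{equation}
with real parameters that may depend on $e$. The \emph{trivial} choice is $(z,u,v,t)=(1,0,0,1)$.

Suppose that $D_{xy}=1=-D_{yx}$. Let $\Theta$ be the antilinear, order-reversing map with $\Theta\psi_x=\bar\psi_y$ and $\Theta\bar\psi_x=\psi_y$. For a single color and flavor we have $H_e=\bar\psi_x\Theta\bar\psi_x+\psi_x\Theta\psi_x$ and $H_e^2=2\sigma_x\sigma_y$. In the basis $(\phi_i)=(1,\sigma_x,\bar\psi_x,\psi_x)$, this gives
\begin{equation}\label{eq:A}
 \mathcal{K}_e=\sum_{i,j}A_{ij}\,\phi_i\,\Theta\phi_j,\qquad
 A=z\begin{pmatrix}1&v\\u&uv+t^2\end{pmatrix}\oplus\begin{pmatrix}zt&0\\0&zt\end{pmatrix}.
\end{equation}
All nonzero terms are even. So for many colors and flavors the same formula holds with ordered products $\phi_I$ and the tensor power of $A$.

The $\phi_I$ span a Fock space on which the color group acts. For each flavor its Howe partner is $\mathrm{GL}(2)$, and $A^{\otimes N}$ is, up to a scalar, an element of that partner or a limit of such elements. This is the reason why (\ref{eq:link}) is both Gaussian and gauge invariant. The trivial choice gives $A=1$. We call the parameters \emph{admissible} if $\|A\|\leq1$. Reversing the orientation of $e$ transposes $A$, so it preserves admissibility. Two examples will be needed:
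\begin{equation}\label{eq:examples}
 (z,u,v,t)=(1,0,0,0),\qquad (z,u,v,t)=(\cos h,\tan h,-\tan h,1/\cos h).
\end{equation}
The first cuts the link, and $A$ is the vacuum projector. In the second, $A$ is a rotation.

\subsection{Reflections}

Let $\vartheta$ be the reflection in a pair of opposite hyperplanes that bisect links and split $\Lambda$ into halves $\Lambda_\pm$. The crossing links are pairwise disjoint. In the integral of a gauge-invariant expression, we may therefore set $U=1$ on all of them.

We also choose convenient signs. Keep $\eta$ inside $\Lambda_+$, put $\eta_{x,\vartheta x}=1$ on crossing links with $x\in\Lambda_+$, and put $\eta_{\vartheta y,\vartheta x}=\eta_{xy}$ for $x,y\in\Lambda_+$. The products around plaquettes and straight loops are again $-1$, so this choice is permitted.

Extend $\Theta$ by $\Theta\psi_x=\bar\psi_{\vartheta x}$, $\Theta\bar\psi_x=\psi_{\vartheta x}$, and $(\Theta F)(U)=\overline{F(U\circ\vartheta)}$. Then $\Theta\sigma_x=\sigma_{\vartheta x}$ and $\Theta H_e=H_{\vartheta e}$. For $F,F'$ depending only on the variables inside $\Lambda_+$, define
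\begin{equation}\label{eq:form}
 (F,F')=\int dU\,\mathrm{e}^W\int_{\psi,\bar\psi}F\,\Theta F' .
\end{equation}
This form is positive semidefinite \cite{OS}. Indeed, the action of a crossing plaquette is a positive combination of terms $f\,\Theta f$. Hence $\mathrm{e}^W$ is a uniformly convergent sum of such terms, and $(F,F)$ is a sum of absolute squares. The same holds without the Grassmann variables.

Let $F$ and $\Theta F'$ be the even factors belonging to the two halves, and let the crossing links carry the factors (\ref{eq:link}). By (\ref{eq:A}), the total integral is
\begin{equation}
 Z[F,\mathcal{A},F']=\sum_{I,J}\mathcal{A}_{IJ}\,(F\phi_I,F'\phi_J),
\end{equation}
where $\mathcal{A}$ is the tensor product of the matrices $A$ over all crossing links, colors and flavors. The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:CS}
 |Z[F,\mathcal{A},F']|^2\leq\|\mathcal{A}\|^2\,Z[F,1,F]\,Z[F',1,F'] .
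\end{equation}

\head{Fact 1.} \emph{If every link carries admissible parameters, the resulting massless partition function has modulus at most $Z$.}

\medskip\noindent\textit{Proof.} We use the maximization argument of \cite{DLS,Lieb}. Consider the finite set formed by the given parameters, their orientation reversals, and the trivial choice. Among the assignments from this set that maximize the modulus, take one with the fewest nontrivial links. If a nontrivial link is present, apply (\ref{eq:CS}) to a reflection that bisects it. Both assignments on the right-hand side must be maximizers. Their crossing links are trivial, so one of them has fewer nontrivial links. This is a contradiction. \hfill$\square$

\medskip With $\mathcal{A}=1$, inequality (\ref{eq:CS}) is the hypothesis of the chessboard estimate \cite[Theorem 4.1]{FILS}. Applying that theorem in each direction in turn gives the following.

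\head{Fact 2.} \emph{Let $\Lambda$ be tiled by a rectangular array of $B$ congruent boxes, whose number in each direction is even or equal to one. For each box $Q$, let $O_Q$ be a bounded, real, gauge-invariant function of the links inside $Q$, multiplied by $\exp\sum_{x\in Q}m_x\sigma_x$ with real $m_x$. Let $O_Q^{\rm per}$ be the product of the $B$ copies of $O_Q$ obtained by repeated reflection in the faces of the boxes. Then}
\begin{equation}
 \Big|\Big\langle\prod\nolimits_QO_Q\Big\rangle_m\Big|\leq\prod\nolimits_Q\langle O_Q^{\rm per}\rangle_m^{1/B}.
\end{equation}
\emph{The same holds for $\E_\YM$ and functions of the gauge field.}

\medskip Here is a first consequence. Cutting all links except those of a perfect matching makes the determinant equal to one. By Fact 1,
\begin{equation}\label{eq:ZYM}
 Z\geq Z_\YM .
\end{equation}
For $S\subset\Lambda$ let $1_S$ be the corresponding projector, and define
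\begin{equation}
 R_S=\frac{\Det^n(D+1_S)}{\Det^nD}.
\end{equation}
Fact 2 with one-site boxes gives $\E R_S\leq(Z(1)/Z)^{|S|/|\Lambda|}$. Since $\|D\|\leq2d$, it follows from (\ref{eq:ZYM}) that
\begin{equation}\label{eq:apriori}
 \E R_S\leq(1+2d)^{nN|S|}
\end{equation}
for all $\beta$ and $L$.

\subsection{The price of color neutrality}

We turn to the use of Howe duality. It shows that, whatever the gluon potential may be, the average of (\ref{eq:intro}) in the pure gauge theory is nearly as large as its maximum.

\head{Fact 3.} \emph{Let $P$ be the Polyakov loop of any column, and let $\Phi(P)=\prod_{j=1}^K\Det(1+q_jP)$ with $q_j\geq0$. Then, for all $\beta\geq0$ and all $L$,}
\begin{equation}
 \E_\YM|\Phi(P)|^2\geq(K+1)^{-N^2}\,\Phi(1)^2 .
\end{equation}

\noindent\textit{Proof.} The function $\Phi(P)$ is the trace of $P\otimes\mathrm{diag}(q_j)$ on the Fock space $\bigwedge(\mathbb{C}^N\otimes\mathbb{C}^K)$. By Howe duality for the pair $(\mathrm{U}(N),\mathrm{GL}(K))$,
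\begin{equation}
 \Phi(P)=\sum\nolimits_\lambda s_{\lambda'}(q)\,\chi_\lambda(P).
\end{equation}
Here $\lambda$ runs through the Young diagrams with at most $N$ rows and $K$ columns, $\chi_\lambda$ is the color character, and the Schur polynomial $s_{\lambda'}(q)$ of the transposed diagram is nonnegative.

For any unitary representation $\pi$ of $\mathsf{G}$ we have $\E_\YM\Tr\pi(P)\geq0$, a positivity familiar from \cite{BS}. To see it, reflect in the time direction and let $P_+$ be the part of the loop in $\Lambda_+$. Then $\Tr\pi(P)=\sum_{i,j}\pi(P_+)_{ij}\,\Theta\,\pi(P_+)_{ij}$.

The product $\chi_\lambda\overline{\chi_\mu}$ is a character, and it contains the singlet when $\lambda=\mu$. Hence $\E_\YM\,\chi_\lambda\overline{\chi_\mu}\geq\delta_{\lambda\mu}$, and
\begin{equation}
 \E_\YM|\Phi(P)|^2\geq\sum\nolimits_\lambda s_{\lambda'}(q)^2\geq\Phi(1)^2\Big/\sum\nolimits_\lambda\chi_\lambda(1)^2 .
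\end{equation}
The last sum is the dimension of the span of the matrix coefficients of these representations of $\mathrm{U}(N)$. Those are linear combinations of products of at most $K$ minors. They have degree at most $K$ in each of the $N^2$ matrix entries, so the dimension is at most $(K+1)^{N^2}$. \hfill$\square$

\section{Where the Matsubara gap fails}\label{sect:boxes}

\subsection{Rough and twisted boxes}

Let $\ell\geq2$ be an integer, let $\epsilon>0$, and let $L$ be a multiple of $4\ell$. From now on a \emph{box} is a set
\begin{equation}
 Q=\mathbb{Z}_{L_0}\times\big(\ell\,\mathbf{j}+\{0,\dots,2\ell-1\}^\nu\big),\qquad\mathbf{j}\in\mathbb{Z}^\nu .
\end{equation}
Every plaquette lies in some box. According to $\mathbf{j}$ modulo $2$, the boxes fall into $2^\nu$ tilings. Each tiling has $B=(L/2\ell)^\nu$ boxes, and Fact 2 applies to it.

Using the operator norm, we call a box \emph{rough} if it contains a plaquette with $\|U_p-1\|>\epsilon$. We call it \emph{twisted} if it is not rough and contains a column with $\|P_\bx-1\|>1$. It is \emph{bad} if it is rough or twisted. These events are invariant under gauge transformations and under the spatial reflections of the box.

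In the pure gauge theory, rough boxes are easily suppressed. A plaquette with $\|U_p-1\|>\epsilon$ lowers $W$ by at least $\beta\epsilon^2/2$ from its maximum $W_{\max}$. For $\beta\geq2$, restricting all links to within $\beta^{-1/2}$ of the identity gives $Z_\YM\geq\mathrm{e}^{W_{\max}}\beta^{-C|\Lambda|}$. Thus, for any tiling,
\begin{equation}\label{eq:rough}
 \mathbb{P}_\YM(\text{all boxes are rough})^{1/B}\leq\mathrm{e}^{-\beta\epsilon^2/2}\beta^{C\ell^\nu}.
\end{equation}
By Fact 2, the right-hand side also bounds the probability that a given box is rough. For fixed $\ell$ and $\epsilon$ it tends to zero as $\beta\to\infty$, uniformly in $L$.

\subsection{Flat boxes}

Let $D_Q$ be the restriction of $D$ to $Q$. Suppose that all plaquettes in $Q$ equal one. We can then gauge the spatial links to one and put the same holonomy $P$ on one temporal link of each column. The temporal and spatial parts of $D_Q$ anticommute.

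If $P$ has the eigenvalues $\mathrm{e}^{\mathrm{i}\theta_i}$, the temporal part on a column has the singular values
\begin{equation}\label{eq:mats}
 2\,|\sin\varphi_{ik}|,\qquad \varphi_{ik}=\frac{(2k+1)\pi+\theta_i}{L_0},\qquad k=0,\dots,L_0-1 .
\end{equation}
Let $s_j\leq2\nu$, for $j=1,\dots,(2\ell)^\nu$, be the singular values of the spatial hopping matrix for one color and one time slice. Define $\omega_j\geq0$ by $4\sinh^2\omega_j=m^2+s_j^2$. Since $L_0$ is even,
\begin{equation}
 \prod\nolimits_k(4\sinh^2\omega+4\sin^2\varphi_{ik})=(2\cosh L_0\omega+2\cos\theta_i)^2 .
\end{equation}
Taking the square root of $\Det(m^2-D_Q^2)$, we obtain
\begin{equation}\label{eq:F}
 \Det(D_Q+m)=F_m(P)\equiv\prod\nolimits_j\Det\big(2\cosh L_0\omega_j+P+P^{-1}\big).
\end{equation}

Each factor is largest at $P=1$. If $\|P-1\|\geq1$, then $\cos\theta_i\leq1/2$ for some $i$. For $0\leq m\leq1$ the $\omega_j$ are bounded, so there is a constant $c_1\in(0,1]$ with
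\begin{equation}
 F_m(P)\leq F_m(1)\,\mathrm{e}^{-8c_1\ell^\nu}\qquad(\|P-1\|\geq1).
\end{equation}
At $P=1$ all singular values of $D_Q$ are at least $2\sin(\pi/L_0)$. Therefore $F_m(1)\leq F_0(1)\,\mathrm{e}^{Cm^2\ell^\nu}$. We fix $m_0\in(0,1/(1+2d)]$ with $Cm_0^2\leq c_1$. This choice does not depend on $\ell$.

The configuration space of a box is compact. As $\epsilon\to0$, every limit point of twisted configurations is flat with $\|P-1\|\geq1$. Hence there is an $\epsilon_0(\ell)>0$ such that, for $\epsilon\leq\epsilon_0(\ell)$,
\begin{equation}\label{eq:twisted}
 \Det(D_Q+m_0)\leq F_0(1)\,\mathrm{e}^{-6c_1\ell^\nu}\qquad\text{if $Q$ is twisted}.
\end{equation}

\subsection{A matching lower bound}

Cut all links between the boxes of a tiling. Fact 1, followed by Fact 2 for the pure gauge theory, gives
\begin{equation}
 Z\geq Z_\YM\,\E_\YM\prod\nolimits_Q\Det^nD_Q\geq Z_\YM\big(\E_\YM\Det^nD_Q\big)^B .
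\end{equation}
Let $P$ be the Polyakov loop of a fixed column in $Q$. The difference $\Det^nD_Q-F_0(P)^n$ is continuous and vanishes on flat configurations. By (\ref{eq:rough}), used with arbitrarily small $\epsilon$, its expectation tends to zero as $\beta\to\infty$, uniformly in $L$.

With $q_j=\mathrm{e}^{-L_0\omega_j}$ we have
\[
 2\cosh L_0\omega_j+P+P^{-1}=q_j^{-1}(1+q_jP)(1+q_jP^{-1}).
\]
So Fact 3 applies to $F_0(P)^n$, with $K=n(2\ell)^\nu$. For large $\ell$ we have $\frac12(K+1)^{-N^2}\geq\mathrm{e}^{-c_1\ell^\nu}$. We conclude that, for large $\ell$ and for $\beta$ large depending on $\ell$,
\begin{equation}\label{eq:lower}
 Z\geq Z_\YM\big(F_0(1)^n\,\mathrm{e}^{-c_1\ell^\nu}\big)^B .
\end{equation}

\subsection{Bad boxes are rare}

We need the probability of bad boxes in the presence of mass insertions.

\head{Fact 4.} \emph{There are constants $C_0,\ell_0$ with the following property. Let $\ell\geq\ell_0$, $\epsilon\leq\epsilon_0(\ell)$, and $\kappa\geq4$, and let $\beta$ be large depending on $\ell,\epsilon,\kappa$. Then, for every $S\subset\Lambda$ and every set $\mathcal{B}$ of boxes from one tiling,}
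\begin{align}
 \E\big[R_S\,;\ \text{all $Q\in\mathcal{B}$ are bad}\big]&\leq C_0^{|S|}\,\mathrm{e}^{-c_1\ell^\nu|\mathcal{B}|},\label{eq:bad}\\
 \E\big[R_S\,;\ \text{all $Q\in\mathcal{B}$ are rough}\big]&\leq C_0^{|S|}\,\mathrm{e}^{-\kappa\ell^\nu|\mathcal{B}|}.\label{eq:vbad}
\end{align}

\noindent\textit{Proof.} Put $C_0=m_0^{-nN}$. Prescribe for each box in $\mathcal{B}$ whether it is rough or twisted, and apply Fact 2. The periodic extension of $S\cap Q$ is a set $S'$ with $|S'|=B\,|S\cap Q|$. There are three kinds of boxes.

A box outside $\mathcal{B}$ contributes at most $C_0^{|S\cap Q|}$, by (\ref{eq:apriori}).

For a rough box, use $\Det^n(D+1_{S'})\leq(1+2d)^{nN|\Lambda|}$ together with (\ref{eq:ZYM}) and (\ref{eq:rough}). Its contribution is at most $\mathrm{e}^{C\ell^\nu}\mathrm{e}^{-\beta\epsilon^2/2}\beta^{C\ell^\nu}$. For large $\beta$ this is at most $\mathrm{e}^{-\kappa\ell^\nu}$, which proves (\ref{eq:vbad}).

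For a twisted box, note that every principal minor of $D$ is zero or an absolute square. Thus $\Det(D+\mathrm{diag}(m_x))$ is a polynomial with nonnegative coefficients, of degree at most $N$ in each $m_x$. It follows that
\begin{equation}
 \Det^n(D+1_{S'})\leq C_0^{|S'|}\,\Det^n(D+m_0).
\end{equation}
The difference between $D$ and $\bigoplus_QD_Q$ has rank at most $C\ell^{\nu-1}B$ and norm at most $2d$. Also, $(\bigoplus_QD_Q+m_0)^{-1}$ has norm at most $1/m_0$. Hence
\begin{equation}
 \Det^n(D+m_0)\leq\mathrm{e}^{C\ell^{\nu-1}B}\prod\nolimits_Q\Det^n(D_Q+m_0).
\end{equation}
If all boxes are twisted, we may insert (\ref{eq:twisted}). We then integrate and divide by (\ref{eq:lower}). The factors $Z_\YM$ and $F_0(1)$ cancel. The contribution of a twisted box is therefore at most $C_0^{|S\cap Q|}\,\mathrm{e}^{C\ell^{\nu-1}-5c_1\ell^\nu}$, which for large $\ell$ is at most $C_0^{|S\cap Q|}\,\mathrm{e}^{-4c_1\ell^\nu}$.

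Summing over the $2^{|\mathcal{B}|}$ prescriptions gives (\ref{eq:bad}) for large $\ell$. \hfill$\square$

\section{Repairing the Dirac operator}\label{sect:repair}

The constant $c_1$ is small, so we cannot afford to pay a fixed factor for every site of a twisted box. We shall restore the gap by changing only a small fraction $1/r$ of its links. The changes respect the chiral block structure.

Let $r\geq L_0$ be even, let $\ell\geq2d^2r^2$ be a multiple of $r$, and let $\epsilon\leq1/(2d^2r^2)$. The parameters will be fixed in the order $r$, $\ell$, $\epsilon$, $\beta$.

\subsection{A gapped reference operator}

Let $\rho_1(\bx)$ and $\rho_2(\bx)$ be the spatial sup-distances from $\bx$ to the union of the bad boxes and of the rough boxes, respectively. Thus $\rho_1\leq\rho_2$. Define
\begin{equation}
 a=\min\{1,(\rho_1/\ell-3)_+\},\qquad b=\min\{1,(\rho_2/\ell-1)_+\}.
\end{equation}
Both functions are $1/\ell$-Lipschitz. We give the link from $x$ to $x+\hat\mu$ the weight
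\begin{equation}
 w=\begin{cases}1&\text{if $\mu=1$ and $x_1$ is even},\\
 a(\bx)&\text{if $\mu=1$ and $x_1\equiv-1$ mod $r$ (a \emph{grid link})},\\
 b(\bx)&\text{otherwise}.\end{cases}
\end{equation}
Let $D'$ be $D$ with each link multiplied by its weight, and let $M'$ be its even-odd block.

\head{Fact 5.} \emph{For every gauge field, $\|M'^{-1}\|\leq r$. Moreover, with $\zeta=1/(8dr)$,}
\begin{equation}\label{eq:CT}
 \|(M'^{-1})_{yx}\|\leq2r\,\mathrm{e}^{-\zeta|x-y|}.
\end{equation}

\noindent\textit{Proof.} Write $D'=\sum_\mu D'_\mu$ according to the direction of the links. Then
\begin{equation}\label{eq:square}
 D'^\dagger D'=\sum\nolimits_\mu D_\mu'^\dagger D'_\mu-\sum\nolimits_{\mu<\mu'}\{D'_\mu,D'_{\mu'}\}.
\end{equation}
An anticommutator connects opposite corners of a plaquette $p$, by two paths of opposite sign. Parallel links of $p$ have weights that differ by at most $1/\ell$. Each entry therefore has norm at most $w_1w_2\|U_p-1\|+2/\ell$, where $w_1,w_2$ are the weights along one path. If $\|U_p-1\|>\epsilon$, then $p$ lies in a rough box and $b=0$ at its corners. Since one of the two directions is not $1$, we then have $w_1w_2=0$. So the last sum in (\ref{eq:square}) has norm at most $2d^2(\epsilon+2/\ell)\leq3/r^2$.

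The operator $D_0'$ is a direct sum over columns. If $\rho_1(\bx)\geq2\ell$, then $b(\bx)=1$ and $\|P_\bx-1\|\leq1$. By (\ref{eq:mats}), the singular values on that column are at least $2\sin(2\pi/3L_0)\geq2/r$.

If $\rho_1(\bx)<2\ell$, consider the segment of $r$ sites in direction $1$ that contains $x$ and lies between two successive grid links. Both grid links have weight zero, so the segment is a direct summand of $D_1'$. On it, the even-odd block of $D_1'$ is block bidiagonal with $r/2$ unitary diagonal blocks, and its off-diagonal blocks are contractions. A finite Neumann series bounds the norm of its inverse by $r/2$.

Thus $D_0'^\dagger D_0'+D_1'^\dagger D_1'\geq4/r^2$, and (\ref{eq:square}) gives $D'^\dagger D'\geq1/r^2$.

For (\ref{eq:CT}), conjugate $M'$ by the multiplication operator $\mathrm{e}^{\zeta|\,\cdot\,-x|}$. This changes $M'$ by at most $2d(\mathrm{e}^\zeta-1)\leq1/(2r)$ in norm. The conjugated inverse therefore has norm at most $2r$. \hfill$\square$

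\subsection{Self-avoiding paths of defects}

We now include flavor. Put $\mathbf{M}=M\otimes1_n$ and $\mathbf{M}'=M'\otimes1_n$, with inverses $G$ and $G'$. An \emph{index} is a triple of a site, a color and a flavor. A \emph{defect} $\alpha$ is a triple of a link, a color and a flavor, and it is \emph{present} if the link has weight $w<1$.

Splitting each link matrix into its rows, we write
\begin{equation}
 \mathbf{M}'=\mathbf{M}+\sum\nolimits_{\alpha\ \rm present}u_\alpha v_\alpha^\dagger .
\end{equation}
The vectors $u_\alpha$ and $v_\alpha$ have norm at most one. They are supported at the even and the odd end of the link, respectively. For a set $\omega$ of present defects, let $V_\omega=\sum_{\alpha\in\omega}u_\alpha v_\alpha^\dagger$.

Let $u,v$ be the matrices with columns $u_\alpha,v_\alpha$, and put $\Gamma=v^\dagger G'u$. Then
\begin{equation}
 G=G'+G'u\,(1-\Gamma)^{-1}v^\dagger G' .
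\end{equation}
If $I$ is a set of $k$ even indices and $J$ a set of $k$ odd indices, the Schur complement formula gives
\begin{equation}
 \Det G_{JI}\;\Det(1-\Gamma)=\Det\begin{pmatrix}G'_{JI}&-(G'u)_J\\(v^\dagger G')_I&1-\Gamma\end{pmatrix}.
\end{equation}
Expand the right-hand side in permutations. Following a permutation from an element of $I$ leads through distinct defects to an element of $J$. This yields a system $\Omega$ of $k$ disjoint self-avoiding paths. Let $\omega$ be the set of defects they visit. The sum over the permutations of the remaining defects is the principal minor of $1-\Gamma$ on the complement of $\omega$. That minor equals $\Det(\mathbf{M}+V_\omega)/\Det\mathbf{M}'$, while $\Det(1-\Gamma)=\Det\mathbf{M}/\Det\mathbf{M}'$. We obtain the finite expansion
\begin{equation}\label{eq:saw}
 \Det G_{JI}=\sum_\Omega\pm\,\Big(\prod_{\text{steps of }\Omega}G'_{\rm step}\Big)\,\frac{\Det(\mathbf{M}+V_\omega)}{\Det\mathbf{M}} .
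\end{equation}
Each $G'_{\rm step}$ is a matrix element of $G'$ between vectors of norm at most one that are supported at single sites.

Let $S$ be the set of endpoints of the links in $\omega$, so that $|S|\leq2|\omega|$. Let $g$ be the restriction of $G$ to $S$. From the block form of $D^{-1}$ we have $R_S=\Det(1+g^\dagger g)$. The matrix $V_\omega$ has rank at most $|\omega|$ and norm at most $2d$. By the Cauchy--Binet and Cauchy--Schwarz inequalities,
\begin{equation}\label{eq:ratio}
 \Big|\frac{\Det(\mathbf{M}+V_\omega)}{\Det\mathbf{M}}\Big|^2=|\Det(1+V_\omega g)|^2\leq\Det(1+V_\omega V_\omega^\dagger)\,R_S\leq C^{|\omega|}R_S .
\end{equation}
Only the first power of $R_S$ appears, which is what Fact 4 controls.

\head{Fact 6.} \emph{There is a constant $c_2$ such that, for any $r$, for $\ell$ large, $\epsilon$ small and $\beta$ large (chosen in this order), every fixed set $\omega$ of defects satisfies}
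\begin{equation}\label{eq:defects}
 \E\big[R_S\,;\ \text{all defects of $\omega$ are present}\big]\leq\big(C\mathrm{e}^{-c_2r}\big)^{|\omega|}.
\end{equation}

\noindent\textit{Proof.} We use Fact 4 with $\kappa=r$. A present defect on a grid link lies within spatial distance $4\ell$ of a bad box. Any other present defect lies within distance $2\ell$ of a rough box.

Suppose first that at least half of the defects of $\omega$ are on grid links. Among those, choose a maximal subset whose mutual spatial distances exceed $10\ell$. A spatial ball of radius $10\ell$ carries at most $C\ell^\nu/r$ grid defects. So the subset has $s\geq r|\omega|/(C\ell^\nu)$ elements. Each element has a bad box within distance $4\ell$, and these boxes are distinct. There are at most $C^s$ ways to choose them, and at least $2^{-\nu}s$ of the chosen boxes belong to one tiling. By (\ref{eq:bad}), the expectation is at most
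\begin{equation}
 C_0^{2|\omega|}\big(C\mathrm{e}^{-2^{-\nu}c_1\ell^\nu}\big)^s .
\end{equation}
For large $\ell$ the bracket is at most $\mathrm{e}^{-2^{-\nu-1}c_1\ell^\nu}$, and (\ref{eq:defects}) follows.

Otherwise, apply the same construction to the defects that are not on grid links. It yields $s\geq|\omega|/(C\ell^\nu)$ distinct rough boxes. By (\ref{eq:vbad}), the expectation is at most $C_0^{2|\omega|}(C\mathrm{e}^{-2^{-\nu}r\ell^\nu})^s$, with the same conclusion. \hfill$\square$

\subsection{Proof of Theorem 1}

Take the $L^2(\E)$-norm of (\ref{eq:saw}). We sum over all possible path systems, with the indicator that their defects are present. By (\ref{eq:ratio}) and (\ref{eq:defects}), each visited defect contributes a factor $C\mathrm{e}^{-c_2r/2}$. We locate a defect at the even end of its link. By (\ref{eq:CT}), a step from $x$ to $y$ then contributes at most $4r\,\mathrm{e}^{-\zeta|x-y|}$.

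Now drop the constraint of self-avoidance. There are $2dnN$ defects at each even site, and
\begin{equation}
 \sum\nolimits_y4r\,\mathrm{e}^{-\zeta|x-y|/2}\leq Cr^{d+1}.
\end{equation}
So the sum over all paths from $x$ to $y$ is at most
\begin{equation}
 Cr^{d+1}\,\mathrm{e}^{-\zeta|x-y|/2}\sum_{j\geq0}\big(Cr^{d+1}\mathrm{e}^{-c_2r/2}\big)^j .
\end{equation}
We fix $r$ so large that the bracket is at most $1/2$. Then we fix $\ell$, $\epsilon$ and $\beta_0$ as in Fact 6, and put $L_\ast=4\ell$. With $c=\zeta/2$, we have proved that
\begin{equation}\label{eq:minors}
 \big(\E\,|\Det G_{JI}|^2\big)^{1/2}\leq\sum_{\pi:I\to J}\ \prod_{i\in I}C\mathrm{e}^{-c|i-\pi(i)|}
\end{equation}
for all $\beta\geq\beta_0$. The sum runs over bijections, and the distance between indices is that between their sites.

The case $k=1$ is the bound on $T$ in (\ref{eq:main}).

Next, let $I$ and $J$ each consist of the $n$ flavors at one site and color. Then (\ref{eq:minors}) shows that the entries of $M^{-1}$ decay exponentially in $L^{2n}(\E)$. By H\"older's inequality, $\E\,\Tr(M^\dagger M)^{-n}\leq C|\Lambda|$. This implies the bound on $\mathcal{N}(\lambda)$.

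Finally, let $A_\ast$ be the supremum over $i$ of $\sum_jC\mathrm{e}^{-c|i-j|}$. It is bounded uniformly in $L$. For fixed $I$, the sum over $J$ of the right-hand side of (\ref{eq:minors}) is at most $A_\ast^k$. Hence the sum of its squares is at most $A_\ast^{2k}$, and
\begin{equation}
 \frac{Z(m)}{Z}=\E\,\Det(1+m^2G^\dagger G)=\sum_{I,J}m^{2|I|}\,\E\,|\Det G_{JI}|^2\leq(1+A_\ast^2m^2)^{nN|\Lambda|/2}.
\end{equation}
Since $Z(m)$ is a polynomial with nonnegative coefficients, $\ln Z(m)$ is increasing and convex in $\ln m$. Therefore
\begin{equation}
 0\leq m\,\frac{d}{dm}\ln Z(m)\leq\ln\frac{Z(\mathrm{e}m)}{Z(m)}\leq\ln\frac{Z(\mathrm{e}m)}{Z}\leq Cm^2|\Lambda| .
\end{equation}
This is the bound on $\Sigma(m)$, and the proof is complete. \hfill$\square$

\section{Case study: strong coupling in four dimensions}\label{sect:strong}

We now prove Theorem 2, so $d=4$ and $n=1$. By Wick's rule, $T(x,y)=\langle\sigma_x\sigma_y\rangle$ and $\langle\sigma_x\rangle=0$.

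\subsection{An infrared bound from flavor rotations}

Put the rotation (\ref{eq:examples}) on every link $e=(x,y)$, with angle $h_e=\tau(f_x-f_y)$ for a real function $f$ on $\Lambda$. By Fact 1, the partition function is largest at $\tau=0$. Its second-order term gives, with the lattice Laplacian $\Delta$,
\begin{equation}
 \sum_{x,y}(\Delta f)_x\,T(x,y)\,(\Delta f)_y\leq\sum_{e}(f_x-f_y)^2\,\big(N-\langle H_e\rangle\big).
\end{equation}
Reflection positivity across $e$ gives $\langle H_e\rangle\geq0$. With $\gamma(p)=\frac14\sum_\mu\cos p_\mu$, we obtain an infrared bound in the sense of \cite{FSS}:
\begin{equation}
 \widehat T(p)\leq\frac{N}{8(1-\gamma(p))}\qquad(p\neq0).
\end{equation}
Since $T(0,\cdot)$ is supported on odd sites, both $\widehat T$ and $\gamma$ change sign when all components of $p$ are shifted by $\pi$. Also, $\bar T=2\widehat T(0)/|\Lambda|$. Thus
\begin{equation}\label{eq:sumrule}
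 \frac18\sum_{y\sim0}T(0,y)=\frac{2}{|\Lambda|}\sum_{\gamma(p)>0}\widehat T(p)\gamma(p)\leq\bar T+\frac N8\,\frac1{|\Lambda|}\sum_{p\neq0}\frac{2\gamma_+(p)}{1-\gamma(p)} .
\end{equation}

Let $\mathrm{Av}$ be the average over $p_0\in(2\pi/L_0)\mathbb{Z}_{L_0}$ and over continuous spatial momenta, and put $\mathcal{W}=\mathrm{Av}\,(1-\gamma)^{-1}$. As $L\to\infty$, the last normalized sum in (\ref{eq:sumrule}) tends to
\begin{equation}\label{eq:kappa}
 \mathrm{Av}\,\frac{\gamma^2+|\gamma|}{1-\gamma^2}\leq\mathcal{W}-1+\sqrt{\mathcal{W}(\mathcal{W}-1)} .
\end{equation}
Here we used the symmetry $\gamma\to-\gamma$ and the Cauchy--Schwarz inequality. The same constant appears in \cite{Taggi}.

The number $\mathcal{W}$ is the sum of the Green's function of the simple random walk on $\mathbb{Z}^4$ over the points $kL_0\hat0$, $k\in\mathbb{Z}$. That function decreases along the axis, so $\mathcal{W}$ is largest for $L_0=4$. There it equals $I_3+2I_4+I_5$, where $I_s$ is the average of $(s-X)^{-1}$ and $X=\cos p_1+\cos p_2+\cos p_3$. Watson's integral \cite{Watson} is $I_3=0.50546\ldots$ For $s>3$, the symmetry of $X$ and its variance $3/2$ give
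\[
 I_s\leq\frac1s\Big(1+\frac{3}{2(s^2-9)}\Big).
\]
Thus $I_4\leq17/56$ and $I_5\leq7/32$, so that $\mathcal{W}<1.3314$. The right-hand side of (\ref{eq:kappa}) is less than $0.996$.

\subsection{The nearest-neighbor correlation}

Fix an even site $x$ and regard $\Psi=\Det M$ as a function of the eight link variables $U_y\equiv U_{xy}$. These occur only in the $N$ rows belonging to $x$. Choosing a basis of the kernel of the other rows, we may write
\begin{equation}
 \Psi=\Det\sum\nolimits_yU_yC_y
\end{equation}
with $N\times N$ matrices $C_y$ that do not depend on the $U_y$. (If the other rows are dependent, take $C_y=0$.) Let $\partial_y\Psi$ be the matrix of derivatives with respect to the entries of $U_y$. Its Hilbert--Schmidt norm is $|\Psi|\,\|(D^{-1})_{yx}\|_{\rm HS}$. With $L^2$-norms taken over the Haar measure of $\mathsf{G}^8$, we claim that
\begin{equation}\label{eq:star}
 \sum\nolimits_y\|\partial_y\Psi\|^2\geq N\,\|\Psi\|^2 .
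\end{equation}

Decompose $\Psi=\sum_{\mathbf k}\Psi_{\mathbf k}$ by the degrees $k_y$ in the $U_y$, where $\sum_yk_y=N$. Each $\Psi_{\mathbf k}$ is a matrix coefficient of $\bigotimes_y\bigwedge^{k_y}\mathbb{C}^N$. The $\mathrm{U}(N)$ Casimir eigenvalue of $\bigwedge^k\mathbb{C}^N$ is $k(N+1-k)$. For $\mathrm{U}(N)$ this gives
\begin{equation}\label{eq:casimir}
 \sum\nolimits_y\|\partial_y\Psi\|^2=\sum\nolimits_{\mathbf k}\Big(N+N^2-\sum\nolimits_yk_y^2\Big)\|\Psi_{\mathbf k}\|^2 ,
\end{equation}
which implies (\ref{eq:star}).

For $\mathrm{SU}(N)$, the norms of the homogeneous components are the same, and components are orthogonal if their degrees differ modulo $N$. The components of $\partial_y\Psi$ have total degree $N-1$, so they stay orthogonal and (\ref{eq:casimir}) still holds. In $\Psi$ itself, only the terms with some $k_y=N$ interfere. They are the constants $c_y=\Det C_y$. With $Y=\sum_{y<y'}|c_yc_{y'}|$, we get
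\begin{equation}
 \|\Psi\|^2\leq\sum\nolimits_{\mathbf k}\|\Psi_{\mathbf k}\|^2+2Y .
\end{equation}
Consider the component with $k_y=k$ and $k_{y'}=N-k$, where $0<k<N$. If $c_{y'}\neq0$, Schur orthogonality and the inequality of the arithmetic and geometric means show that its squared norm is
\begin{equation}
 |c_{y'}|^2\binom Nk^{-1}\big\|{\textstyle\bigwedge^k}(C_yC_{y'}^{-1})\big\|_{\rm HS}^2\geq|c_y|^{2k/N}|c_{y'}|^{2-2k/N}.
\end{equation}
The lower bound is trivial if $c_{y'}=0$. Pair $k$ with $N-k$ and use $\sum_k2k(N-k)=N(N^2-1)/3$. Then (\ref{eq:casimir}) is at least
\[
 N\sum\nolimits_{\mathbf k}\|\Psi_{\mathbf k}\|^2+\tfrac13N(N^2-1)\,Y .
\]
For $N\geq3$ this proves (\ref{eq:star}).

The eight links enter $W$ through $24$ plaquettes, which contribute at most $24\beta N$ in modulus. So (\ref{eq:star}) yields $\sum_{y\sim x}T(x,y)\geq N\mathrm{e}^{-48\beta N}$. By (\ref{eq:sumrule}),
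\begin{equation}
 \liminf_{L\to\infty}\bar T\geq\frac N8\big(\mathrm{e}^{-48\beta N}-0.996\big).
\end{equation}
This is bounded below by a positive constant for $\beta\leq\beta_1$, if $\beta_1$ is small enough.

\subsection{From long-range order to the condensate}

The last step is an analog of the theorem that long-range order implies spontaneous magnetization; see \cite{KT}. Suppose that $\bar T\geq t>0$, and put $q=|\Lambda|^{-1}\ln(Z(m)/Z)$. Let $j=\lceil1/(m\sqrt t)\rceil$, and take $L$ so large that $2j\leq|\Lambda|$.

By averaging over all choices, there is a set $S$ of $j$ even and $j$ odd sites such that $T$, summed over its even-odd pairs, is at least $j^2t$. Let $g$ be the restriction of $M^{-1}$ to $S$. Fact 2 with one-site boxes gives
\begin{equation}
 \mathrm{e}^{2jq}\geq\Big\langle\mathrm{e}^{m\sum_{x\in S}\sigma_x}\Big\rangle=\E\,\Det(1+m^2g^\dagger g)\geq1+m^2j^2t\geq2 .
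\end{equation}
Hence $q\geq(\ln2)/2j$.

Fact 2 at mass $m$ also gives $\langle\mathrm{e}^{-m\sigma_x}\rangle_m\leq\mathrm{e}^{-q}$. The left-hand side is the gauge-field average of $\Det(1-X_x)$, where
\[
 X_x=m\big((D+m)^{-1}\big)_{xx}=m^2\big((m^2-D^2)^{-1}\big)_{xx}.
\]
Since $0\leq X_x\leq1$, we have $\Det(1-X_x)\geq1-\Tr X_x$. The average of $\Tr X_x$ is $m\Sigma(m)$. Therefore $m\Sigma(m)\geq1-\mathrm{e}^{-q}$, and
\begin{equation}
 \liminf_{m\downarrow0}\,\liminf_{L\to\infty}\Sigma(m)\geq\tfrac12\sqrt t\,\ln2>0 .
\end{equation}
This proves Theorem 2. The corollary follows from Theorems 1 and 2 by taking $L\to\infty$ through the multiples of $L_\ast$. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{Anderson} P.W.\ Anderson, Phys.\ Rev.\ \textbf{109} (1958) 1492.
\bibitem{BC} T.\ Banks and A.\ Casher, Nucl.\ Phys.\ B \textbf{169} (1980) 103.
\bibitem{BCK} M.\ Biskup, L.\ Chayes and S.A.\ Kivelson, Ann.\ Henri Poincar\'e \textbf{5} (2004) 1181.
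\bibitem{BS} C.\ Borgs and E.\ Seiler, Commun.\ Math.\ Phys.\ \textbf{91} (1983) 329.
\bibitem{CT} J.M.\ Combes and L.\ Thomas, Commun.\ Math.\ Phys.\ \textbf{34} (1973) 251.
\bibitem{DLS} F.J.\ Dyson, E.H.\ Lieb and B.\ Simon, J.\ Stat.\ Phys.\ \textbf{18} (1978) 335.
\bibitem{FG} S.\ Fabbri and L.\ Goller, \emph{Chiral long-range order in three Euclidean lattice Gross-Neveu models}, arXiv:2606.13075.
\bibitem{FILS} J.\ Fr\"ohlich, R.\ Israel, E.H.\ Lieb and B.\ Simon, Commun.\ Math.\ Phys.\ \textbf{62} (1978) 1.
\bibitem{FSS} J.\ Fr\"ohlich, B.\ Simon and T.\ Spencer, Commun.\ Math.\ Phys.\ \textbf{50} (1976) 79.
\bibitem{GK} Y.\ Goto and T.\ Koma, \emph{Spontaneous mass generation and chiral symmetry breaking in a lattice Nambu--Jona-Lasinio model}, arXiv:2209.06031.
\bibitem{GPY} D.J.\ Gross, R.D.\ Pisarski and L.G.\ Yaffe, Rev.\ Mod.\ Phys.\ \textbf{53} (1981) 43.
\bibitem{Howe} R.\ Howe, \emph{Remarks on classical invariant theory}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{313} (1989) 539.
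\bibitem{KT} T.\ Koma and H.\ Tasaki, Commun.\ Math.\ Phys.\ \textbf{158} (1993) 191.
\bibitem{Lieb} E.H.\ Lieb, Phys.\ Rev.\ Lett.\ \textbf{73} (1994) 2158.
\bibitem{OS} K.\ Osterwalder and E.\ Seiler, Ann.\ Phys.\ \textbf{110} (1978) 440.
\bibitem{PW} R.D.\ Pisarski and F.\ Wilczek, Phys.\ Rev.\ D \textbf{29} (1984) 338.
\bibitem{SS} M.\ Salmhofer and E.\ Seiler, \emph{Proof of chiral symmetry breaking in strongly coupled lattice gauge theory}, Commun.\ Math.\ Phys.\ \textbf{139} (1991) 395; erratum \textbf{146} (1992) 637.
\bibitem{Taggi} L.\ Taggi, \emph{Uniformly positive correlations in the dimer model and phase transition in lattice permutations in $\mathbb{Z}^d$, $d>2$, via reflection positivity}, arXiv:1909.06558 (corrected version).
\bibitem{Tomboulis} E.T.\ Tomboulis, \emph{Chiral symmetry in $SU(N_c)$ gauge theories at high density}, arXiv:1403.0664.
\bibitem{TY} E.T.\ Tomboulis and L.G.\ Yaffe, \emph{Chiral symmetry restoration at finite temperature}, Phys.\ Rev.\ Lett.\ \textbf{52} (1984) 2115.
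\bibitem{Watson} G.N.\ Watson, Quart.\ J.\ Math.\ \textbf{10} (1939) 266.
\bibitem{Weiss} N.\ Weiss, Phys.\ Rev.\ D \textbf{24} (1981) 475.
\bibitem{Z96} M.R.\ Zirnbauer, J.\ Phys.\ A \textbf{29} (1996) 7113.
\bibitem{Z21} M.R.\ Zirnbauer, \emph{Color-Flavor Transformation Revisited}, arXiv preprint (September 2021).
\end{thebibliography}

\end{document}
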